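\documentclass[12pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^1}
\newcommand{\Sg}{\mathfrak S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cB}{\mathcal B}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Mod}{\operatorname{Mod}}

\begin{document}
\title{A Lefschetz theorem for double Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The genus $g$ covers of $\CP$ with prescribed branching over $0$ and $\infty$ form a subvariety of codimension $g$ in a moduli space of pointed curves. It is the locus where two sections of the universal Picard variety meet. We prove that, once the covers whose monodromy is not the full symmetric group are removed, it agrees with a component of the homotopy-theoretic intersection of these sections, in a range of dimensions that grows with the degree and the number of branch points. The range is uniform in the two partitions.

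Thus the fundamental group of the double Hurwitz space is an explicit subgroup of the mapping class group, and its higher homotopy groups vanish in this range. As applications, we determine the first homotopy group contributed by the removed covers, and we prove an analogue of Mumford's conjecture for double Hurwitz spaces. The proof uses ribbon graphs and a join-cut recursion for spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $\al=(\al_1,\dots,\al_m)$ and $\be=(\be_1,\dots,\be_n)$ be partitions of $d$. A meromorphic function $f$ on a curve of genus $g$, with divisor $\sum\al_ip_i-\sum\be_jq_j$, has
$$r=2g-2+m+n$$
branch points in $\C^*$, counted with multiplicity. We assume $r>0$. The pointed curves that carry such a function form a smooth substack of $\cM_{g,m+n}$ of codimension $g$, the \emph{double Hurwitz space} (or double ramification locus). Fixing the branch points leaves finitely many functions, which are counted by the double Hurwitz number.

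Goulden, Jackson and Vakil \cite{gjv} proposed that the structure of these numbers should come from the universal Picard variety. We show that the universal Picard variety governs the homotopy type of the spaces being counted.

A function that is a proper power comes from smaller partitions. We therefore consider the open and closed part $\cD=\cD^g_{\al,\be}$ of the double Hurwitz space on which $f$ is not a proper power. Let $\cH=\cH^g_{\al,\be}\subset\cD$ be the open substack on which the monodromy group of $f$ is $\Sg_d$. Branch points may collide in both spaces. Homotopy groups are taken in the orbifold sense.

\subsection{Motivation from single Hurwitz spaces}
Suppose that only the poles are prescribed, and that $d\ge 2g+n-1$. By Riemann-Roch, the functions on a given pointed curve with given leading terms at the poles form an affine space. The single Hurwitz space is then homotopy equivalent to a torus bundle over $\cM_{g,n}$. This linear structure underlies the ELSV formula \cite{elsv} and Bianchi's models for moduli spaces of curves \cite{bi1}.

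Prescribing the zeros destroys the linear structure. Moreover, the normal bundle of $\cD$ is the dual of the Hodge bundle, so the positivity needed for the classical Lefschetz theorems is absent. There is nevertheless a natural guess. The double Hurwitz space is the locus where the section $\mathcal O(\sum\al_ip_i-\sum\be_jq_j)$ of the universal Picard variety $\Pic^0\to\cM_{g,m+n}$ meets the zero section. In the \emph{homotopy} intersection, equality of the two sections is replaced by a path between them in the Jacobian. Up to homotopy, such a path is a class
$$c\in H^1(C\setminus\{p_i,q_j\};\Z)$$
with values $\al_i$ and $-\be_j$ around the punctures. A point of $\cD$ gives the class of $df/2\pi if$, which is \emph{primitive}, that is, onto $\Z$. Fix a primitive $c$, and let
$$\Gamma\subset\Mod_{g,m+n}=\pi_1(\cM_{g,m+n})$$
be its stabilizer. The corresponding component of the homotopy intersection is $B\Gamma$, and the question is whether $\cD\to B\Gamma$ is highly connected.

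\subsection{Summary of results}
The answer is no for $\cD$ in general, and yes for $\cH$.

\begin{theorem}[Lefschetz theorem]\label{main}
For each $k\ge1$ there is a number $N(k)$ with the following property. If $r\ge N(k)$ and $d\ge N(k)$, then $\cH^g_{\al,\be}$ is connected and
$$\boxed{\ \pi_1(\cH^g_{\al,\be})\cong\Gamma,\qquad \pi_i(\cH^g_{\al,\be})=0\quad(2\le i\le k),\ }$$
where the isomorphism is induced by the inclusion in $\cM_{g,m+n}$.
\end{theorem}

\noindent\emph{Remarks.}

\noindent\emph{1.} The bound does not depend on $\al$ and $\be$. It applies, for example, when $m=n=1$ and $d$ is arbitrarily large compared with $g$. In that case $\cD$ parametrizes the curves $(C,p,q)$ for which $p-q$ has order $d$ in the Jacobian.

\noindent\emph{2.} Both hypotheses are needed. For $g=m=n=1$ we obtain the modular curves $Y_1(d)$, and for $d=2$ we obtain hyperelliptic loci. Their fundamental groups are smaller than $\Gamma$ (for large $g$, in the second case).

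\noindent\emph{3.} Our proof gives only $N(k)\le\exp(O(k^2))$, although we expect a linear bound. We do not address the ELSV-type conjecture of \cite{gjv}, which concerns a compactification of the Picard variety.

\medskip
In Section~\ref{many} we prove the theorem, with a linear range, when one partition has many parts compared with the genus. The tool is a gradient flow for the Abel-Jacobi map.

In Section~\ref{handles} we use ribbon graphs to find, in any family of covers, many pairs of branch points with trivial total monodromy. Such a pair can be moved without affecting the rest of the cover. Section~\ref{complexes} contains two connectivity lemmas that control these movements.

In Section~\ref{joincut} we combine these results into a join-cut recursion for connectivity (Theorem~\ref{recursion}). It trades genus for parts, and so reduces Theorem~\ref{main} to the case of Section~\ref{many}.

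In Section~\ref{applications} we give two applications. First, $\pi_1(\cD)\cong\Gamma$ as well, and if $\cD\setminus\cH$ has codimension $t\le k/2$, then the next non-zero homotopy group of $\cD$ is $\pi_{2t}$ (Corollary~\ref{composite}). Second, for $g$ and $d$ large compared with the cohomological degree,
\begin{equation}\label{mumford}
\boxed{\ H^*(\cH^g_{\al,\be};\Q)\cong\Q[\kappa_1,\kappa_2,\dots]\otimes\Lambda[\nu_3,\nu_5,\nu_7,\dots],\ }
\end{equation}
where $\deg\kappa_i=2i$ and $\deg\nu_j=j$ (Theorem~\ref{cohomology}).

\subsection{Earlier work on the topology of Hurwitz spaces}
Connectedness of Hurwitz spaces with two special fibres was studied by Wajnryb \cite{wa}. The closest results to Theorem~\ref{main} concern the differential $df/f$. Calsamiglia and Deroin \cite{cd} proved that the homologically marked differentials with two simple poles and given periods form a connected set, apart from hyperelliptic exceptions. With Arzhakova \cite{acd} they treated three or more poles, but left aside real periods lying in the rational span of the residues, which is the case of $df/f$. These results concern the action of $\pi_1(\cD)$ on the homology of the curve. They do not determine the group itself or the higher homotopy groups.

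Ellenberg, Venkatesh and Westerland \cite{evw} and Landesman and Levy \cite{ll1,ll2} proved homological stability for Hurwitz spaces with distinct branch points, in ranges that depend on the monodromy group. Wen \cite{we} obtains a range independent of $d$ for the first two homology groups of simple Hurwitz spaces. Factorizations of covers, which account for the difference between $\cD$ and $\cH$, also appear in Bianchi's work on stable cohomology \cite{bi2}. For strata of abelian differentials with many simple zeros, there are analogous results on the fundamental group by Salter \cite{sa}, and on stable cohomology by Chen and Larson \cite{cl} and Tosteson \cite{to}.

Several of our techniques are borrowed. The ribbon graphs are those of \cite[Sect.~2]{gjv}, and the description by periods follows Grushevsky and Krichever \cite{gk}. The index count in Section~\ref{many} is the usual one in Morse-theoretic proofs of Lefschetz theorems; compare \cite{dps}. Tethers, and the method of pushing arcs off a fixed arc, come from Hatcher and Vogtmann \cite{hv} and Hatcher and Wahl \cite{hw}. The retraction in Lemma~\ref{batches}, and its use for homological stability, are Putman's \cite{pu}.

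\subsection{Notation and background}

\subsubsection{Marked covers}
Let $A=S^1\times[0,1]$ be the annulus obtained from $\CP$ by replacing $0$ and $\infty$ with circles of directions. We call its two coordinates the \emph{argument} and the \emph{height}.

A \emph{type} is a compact connected oriented surface $\Sigma$, together with a continuous map $f_0:\Sigma\to A$ that restricts to an orientation-preserving covering $\partial\Sigma\to\partial A$. A type determines $g,\al,\be,d,r$ and the winding class $c:H_1(\Sigma)\to\Z$. It is \emph{primitive} if $c$ is onto.

Let $F(\Sigma)$ be the space of branched covers $f:X\to A$, branched in the interior, together with an identification $\Sigma\cong X$ under which $f=f_0$ on $\partial\Sigma$ and $f\simeq f_0$ relative to $\partial\Sigma$. The identification is taken up to isotopy relative to $\partial\Sigma$. Nearby covers are obtained by changing $f$ over small discs around its branch points. Diffeomorphisms of $A$ that are isotopic to the identity relative to $\partial A$ act continuously by composition. Let $F^\times(\Sigma)$ be the open subset where the monodromy group is $\Sg_d$. For $d\ge3$, a cover with this monodromy does not factor through a non-trivial unbranched cover of $A$, so its winding class is primitive.

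By the standard theory of Hurwitz spaces, $F(\Sigma)$ is a complex manifold of dimension $r$, and the branch divisor defines a holomorphic map $F(\Sigma)\to\operatorname{Sym}^r\C^*$ with discrete fibres. Hence the covers with at most $r-t$ distinct branch points have complex codimension at least $t$. The covers whose branch points have at most $r-t$ distinct arguments have real codimension at least $t$.

\subsubsection{Periods}
Let $\cT=\cT_{g,m+n}$ be Teichm\"uller space, and let $V$ be the first real cohomology of the closed surface. At each $t\in\cT$ there is a unique differential $\omega_t$ with simple poles of residues $\al_i,-\be_j$ and with imaginary periods. Define
$$\Per(t)=[\omega_t/2\pi i]-c\in V.$$
By the reciprocity law for differentials of the third kind, $\Per$ is a lift of the Abel-Jacobi section under the identification $\Pic^0\cong V/V_\Z$.

We have $\Per(t)=0$ exactly when $\omega_t=df/f$ for a function $f$ with winding class $c$. To obtain a point of $F(\Sigma)$, choose such an $f$ and a branch of $\arg f-\arg f_0$. The marking of the boundary is then determined by requiring this branch to vanish there. Thus $F(\Sigma)\to\Per^{-1}(0)$ is a principal $\C$-bundle.

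The group $\Mod_{g,m+n}$ is transitive on primitive classes with the given values around the punctures. Indeed, let $\delta$ be the greatest common divisor of all the parts. Pushing punctures along loops changes $c$ by any element of $\delta V_\Z$, and $\operatorname{Sp}_{2g}(\Z)$ is transitive on vectors of order $\delta$ in $(\Z/\delta)^{2g}$. Hence $\cD=\Per^{-1}(0)/\Gamma$, and \emph{the conclusion of Theorem~\ref{main} says that $F^\times(\Sigma)$ is $k$-connected for a primitive type $\Sigma$.}

\subsubsection{Ribbon graphs}\label{ribbon}
Consider a simply branched cover of an annulus, possibly disconnected. Choose disjoint arcs from the branch points to one boundary circle. The two lifts of an arc that meet at the ramification point form its \emph{doubled lift}. The doubled lifts are the edges of a ribbon graph whose vertices are the circles over the chosen boundary.

For a set $E$ of edges, let $A_E$ be a regular neighbourhood of the boundary circle and the corresponding arcs. This is an annulus. Its preimage is the surface of the spanning subgraph with edge set $E$, with a hole at each vertex.

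\subsubsection{Connectivity}
We use the following results of Galatius and Randal-Williams \cite[Props.~2.5--2.7, Cor.~2.9]{gr1} and Putman \cite[Thm.~D]{pu}. The second extends a lemma of Weiss. As usual, $(-1)$-connected means non-empty.

\begin{enumerate}
\item[C1.] Let $Y$ be a full subcomplex of a simplicial complex $X$. Suppose that $Y\cap\operatorname{Lk}\sigma$ is $(k-p-1)$-connected for each $p$-simplex $\sigma$ with no vertex in $Y$. Then $Y\to X$ is $k$-connected.
\item[C2.] A submersion with $k$-connected fibres is $(k+1)$-connected.
\item[C3.] A map of semisimplicial spaces that is $k$-connected in each degree has $k$-connected realization.
\item[C4.] Let $W_\bullet$ be a semisimplicial set, $Z$ a Hausdorff space, and $X_\bullet\subset W_\bullet\times Z$ a semisimplicial subspace that is open in each degree. If every fibre $|X_\bullet(z)|$ is $k$-connected, then $|X_\bullet|\to Z$ is $(k+1)$-connected.
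\item[C5.] Let $\Sigma$ have genus $g\ge h\ge1$. Let $\mathcal S_h(\Sigma)$ be the complex whose vertices are isotopy classes of oriented embeddings of the one-holed surface of genus $h$, and whose simplices are the collections that can be realized disjointly. Then $\mathcal S_h(\Sigma)$ is $\frac{g-2h-1}{h+1}$-connected. The same holds for the complex $\mathcal{TS}_h$, in which each subsurface comes with an arc joining it to a fixed non-empty finite union of intervals in $\partial\Sigma$.
\end{enumerate}

\section{Double Hurwitz spaces with many parts}\label{many}

\begin{theorem}[Many parts]\label{manyparts}
If $k\ge0$, the type $\Sigma$ is primitive, and $\max(m,n)\ge4g+k+4$, then $F^\times(\Sigma)$ is $k$-connected.
\end{theorem}

\subsection{A flow for the Abel-Jacobi map}
We first fix the curve, and require the periods only to lie in a ball.

\begin{lemma}\label{tube}
Let $C$ be a closed curve of genus $g\ge1$, let $Q\subset C$ be finite and non-empty, and let $\al_1,\dots,\al_s$ be positive integers. Let $P$ be the universal cover of the space of $s$ distinct ordered points in $C\setminus Q$. Let $a:P\to V$ lift a translate of the Abel-Jacobi map of $\sum\al_ip_i$. Then, for any Euclidean norm on $V$, the preimage of every open ball is $(s-2g-2)$-connected.
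\end{lemma}

\begin{proof}
An open ball is an increasing union of balls with generic centres, so we may assume that its centre $u$ is generic. There is a linear isomorphism $w\mapsto\eta_w$ from $V$ to the real harmonic forms on $C$ such that
$$d\langle w,a\rangle=\sum_i\al_i\,\eta_w(dp_i).$$
Choose a metric on $C$ that is flat near $Q$. Let $\rho$ be a smooth positive function on $C\setminus Q$ that equals the distance to $Q$ near $Q$. Let $\xi_w$ be $\rho$ times the vector field dual to $\eta_w$. In polar coordinates one sees that $\xi_w$ extends smoothly to the real oriented blow-up $\widehat C$ of $C$ at $Q$, and is tangent to its boundary.

Consider the flow
$$\dot p_i=-\xi_w(p_i),\qquad w=a(p)-u.$$
At each time all the points follow the same vector field, so they remain distinct and in $C\setminus Q$. We also regard this as a flow on the covering of $\widehat C^s$ pulled back from $V\to V/V_\Z$, on which $a$ is proper. Since
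$$\frac{d}{dt}\frac{|w|^2}{2}=-\sum_i\al_i\rho(p_i)|\eta_w(p_i)|^2\le0,$$
the flow exists for all positive time and preserves the preimage of the ball.

Call $(p,w)$ \emph{critical} if $w\ne0$ and each $p_i\in C$ is either a zero of $\eta_w$ or a point of $Q$. The critical pairs for which $\eta_w$ has only simple zeros, none in $Q$, form a manifold of dimension $2g$. The other critical pairs form a set of smaller dimension. By Sard's theorem, for generic $u$ the critical pairs with $a(p)-w=u$ are isolated and of the first kind.

Suppose that a trajectory never enters the preimage of the ball. Its limit set is connected and lies over critical pairs, so its image in $C^s$ converges, and $w$ converges to some $w_0\neq0$. On each boundary circle of $\widehat C$, the field $-\xi_{w_0}$ has one source and one sink. A point $p_i$ approaching that circle therefore converges to one of them. So the trajectory converges to an equilibrium, and there are only countably many such equilibria.

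We count the unstable directions at one of them. Use local coordinates $z$ for the points at zeros of $\eta_{w_0}$, and polar coordinates $(\rho_j,\theta_j)$ for the points on the boundary. The linearization is block triangular in the order $\rho,z,\theta$, because $\dot\rho_j$ is divisible by $\rho_j$, and $a$ does not depend on $\theta_j$ when $\rho_j=0$. For each boundary point, the eigenvalues in the directions $\rho_j$ and $\theta_j$ are non-zero and of opposite signs.

In the $z$ directions, the flow is a negative gradient flow for $|w|^2/2$. The Hessian is the sum of $|da|^2$ and one non-degenerate saddle for each point. Since $da$ has rank at most $2g$, we obtain at least $s-2g$ positive eigenvalues in all.

By the centre-stable manifold theorem, the trajectories that never enter the preimage of the ball lie in a countable union of $C^1$ submanifolds of codimension at least $s-2g$. Take a disc in $P$ of smaller dimension than this, with boundary in the preimage of the ball. A perturbation makes it miss these submanifolds. By compactness, the flow then carries it into the preimage of the ball in finite time. So the inclusion of that preimage in $P$ is $(s-2g-1)$-connected. Since $P$ is contractible, the result follows.
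\end{proof}

\subsection{Proof of Theorem~\ref{manyparts}}
We need a bound on the covers with small monodromy.

\begin{lemma}\label{small}
Suppose that a cover of primitive type has at least $r-t$ distinct branch points, where $r>2t$, and that its monodromy is not $\Sg_d$. Then it is a composite of two covers of degree at least $2$, and moreover $t\ge1$ and $\max(m,n)\le2t+2$.
\end{lemma}

\begin{proof}
Since $r>2t$, some branch point is simple. A primitive permutation group containing a transposition is symmetric, so $f=f_2\circ f_1$ with both degrees at least $2$. Let $e=\deg f_1$, and let $r'$ be the number of branch points of $f_2$ in $\C^*$, with multiplicity. As $c$ is primitive, $r'\ge1$.

A branch point of multiplicity $\mu$ for $f_2$ has multiplicity at least $e\mu$ for $f$. Hence $1\le(e-1)r'\le t$. By Riemann-Hurwitz, $f_2$ has at most $r'+1$ points over $0$, and likewise over $\infty$. So $\max(m,n)\le e(r'+1)\le2t+2$.
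\end{proof}

Assume $m\ge4g+k+4$. Lemma~\ref{small}, with $t=\lfloor(k+1)/2\rfloor$, shows that $F\setminus F^\times$ has real codimension at least $k+2$. It thus suffices to prove that $\Per^{-1}(0)$ is $k$-connected. For $g=0$ this set is all of $\cT$, so assume $g\ge1$.

Let $s=m-2g+1$, and let $\pi:\cT\to B=\cT_{g,m+n-s}$ forget $p_1,\dots,p_s$. For a continuous function $\epsilon>0$ on $B$, put
$$\cT^\epsilon=\{t:|\Per(t)|<\epsilon(\pi(t))\}.$$
By Lemma~\ref{tube}, the submersion $\cT^\epsilon\to B$ has $k$-connected fibres. By C2, $\cT^\epsilon$ is $k$-connected. It remains to show that $\Per^{-1}(0)$ is a retract of $\cT^\epsilon$ for some $\epsilon$.

Let $Y$ be the $s$-fold fibre power of the universal closed curve over $B$. Let $\widehat Y$ consist of the pairs $(y,v)\in Y\times V$ in which $v$ lifts the Abel-Jacobi image of $\sum\al_ip_i-\sum\be_jq_j$. The map $\widehat Y\to B\times V$ is proper. The space $\cT$ covers a component of the complement of the diagonals in $\widehat Y$, with $v=\Per$.

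At a point of $\widehat Y$, group the marked points into clusters of equal points. The $2g-1$ zeros that were not forgotten lie in distinct clusters. These clusters contain no poles, so they have positive total weight. Translating such a cluster rigidly, in a local coordinate, gives vector fields tangent to all the diagonals. Their images under $dv$ span $V$, because no non-zero holomorphic differential has $2g-1$ zeros.

By a partition of unity, the constant vector fields on $V$ therefore lift linearly to vector fields on $\widehat Y$ tangent to the diagonals. Starting from $(y,v)$, follow the lift of the constant field $-v$ for unit time. This is possible on an open neighbourhood of $\{v=0\}$, which by properness contains a set $\{|v|<\epsilon\}$. The motion preserves the complement of the diagonals, so it lifts to $\cT^\epsilon$, where it gives the retraction. \qed

\section{Handles in families of covers}\label{handles}

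A \emph{handle} of a cover is a closed disc $D$ in the interior of $A$ that contains exactly two branch points, both simple and interior to $D$, such that the monodromy along $\partial D$ is trivial. The two points then have the same transposition, and the preimage of $D$ consists of an annulus and $d-2$ discs. To \emph{erase} the handle is to replace this annulus by two unbranched discs.

From now on we fix $k\ge0$, and put $K=2k+3$.

\begin{proposition}[Handles in families]\label{families}
Suppose that $g$ is sufficiently large in terms of $k$, and that $r\le11g$. Every map $S^j\to F^\times(\Sigma)$ with $j\le k$ is homotopic to a map $\gamma$ for which there are a triangulation of $S^j$, and a set $\cB_v$ of $K$ disjoint discs in $A$ for each vertex $v$, with the following properties.
\begin{enumerate}
\item[(a)] The discs of $\cB_v$ are handles of $\gamma(z)$ for all $z$ in the open star of $v$.
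\item[(b)] If $z$ lies in the open stars of distinct vertices $v_0,\dots,v_p$, then all the discs of $\cB_{v_0},\dots,\cB_{v_p}$ are disjoint. Erasing all of them from $\gamma(z)$ leaves a cover with monodromy $\Sg_d$.
\end{enumerate}
\end{proposition}

\subsection{Handles in a single cover}

\begin{lemma}\label{euclid}
For a connected simply branched cover of an annulus, of genus $h\ge1$, there is a disc containing $2h$ branch points over which the monodromy group has order two.
\end{lemma}

\begin{proof}
Remove $A_E$ from the annulus, where $E$ is a spanning tree of the ribbon graph. What remains has genus $h$ and has a single circle over one boundary. So we may assume that the monodromy there is a cycle $\sigma=(0\ 1\ \cdots\ d-1)$ on all the sheets.

We first find one handle. The ribbon graph on this boundary has one vertex and positive genus, so it has two interlaced edges. The subannulus that they determine carries a cover of genus $1$ with one circle over each boundary. This is an elliptic function with divisor $d(p-q)$, where $p-q$ has some order $N>1$ dividing $d$. Since $Y_1(N)$ is connected, such functions with two distinct branch points form a connected family. It is therefore enough to find a handle for one of them.

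Approach a cusp where the curve becomes $\CP/(0\sim\infty)$, with $p=1$ and $q$ a primitive $N$th root of unity $\zeta$. Up to a constant, the function tends to $((z-1)/(z-\zeta))^d$. This limit is unbranched over $\C^*$ and takes the value $1$ at the node. For a nearby smooth curve, a small disc around $1$ is a handle.

Erasing a handle keeps the cover connected, because of $\sigma$, and lowers the genus by one. Handles of the new cover can be isotoped off the old one. By induction we obtain $h$ disjoint handles. Choosing disjoint arcs to them, we get monodromies $(\tau_1,\tau_1),\dots,(\tau_h,\tau_h)$.

Moving one pair once around another branch point, or around the boundary circle, conjugates the pair by the monodromy there and changes nothing else. So we may conjugate $\tau_i$ by $\sigma$ or by any other $\tau_l$. Using $\sigma$, write $\tau_i=(0\ a_i)$ with $0<a_i<d$. If $a_i>a_l$, conjugation by $\tau_l$ and then by a power of $\sigma$ replaces $a_i$ by $a_i-a_l$. This Euclidean algorithm ends with all the $\tau_i$ equal. A neighbourhood of the resulting arcs and handles gives the required disc.
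\end{proof}

\begin{lemma}\label{subgraph}
For each $h\ge1$ there is a constant $C_h$ such that every connected ribbon graph with $e$ edges and genus $g'\ge h+1$ has a connected subgraph of genus at least $h$ with at most $C_h\,e\,(g')^{-1/4}$ edges.
\end{lemma}

\begin{proof}
Let $s=\lfloor(g'/(h+1))^{1/4}\rfloor$. Cut the walk around a spanning tree into $s$ pieces. This gives subtrees $T_1,\dots,T_s$ that cover the vertices and have at most $2e/s+1$ edges each. Assign each vertex to one subtree containing it. The two ends of an edge outside the spanning tree then give it a class $\{i,j\}$.

An edge of class $\{i,i\}$ forms a cycle with $T_i$. In each non-empty class $\{i,j\}$ with $i\neq j$, choose a reference edge. Every other edge of the class forms a cycle with the reference edge, $T_i$ and $T_j$. These cycles are independent, and span a subspace of the first homology of codimension at most $s^2/2$. Their intersection matrix thus has rank at least $2g'-s^2$.

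The classes divide this matrix into at most $s^4$ blocks, so some block has rank at least $2h$. Choose a non-singular $2h\times2h$ minor in it. The cycles involved lie in a union of at most four subtrees and $4h+2$ further edges. This union is connected, since the part from each of the two classes is connected and the two parts have non-zero intersection pairing. Its intersection form has rank at least $2h$, so its genus is at least $h$.
\end{proof}

\subsection{Proof of Proposition~\ref{families}}
By general position, we may assume that the branch points of every $\gamma(z)$ have at least $r-k$ distinct arguments. By compactness, all their heights lie in some interval $(\epsilon,1-\epsilon)$. Choose $0<\epsilon_{-1}<\epsilon_0<\dots<\epsilon_k<\epsilon$. For a finite union of closed arcs $J\subsetneq S^1$, define the subannulus
$$N_i(J)=(S^1\times[0,\epsilon_i])\cup(J\times[0,1-\epsilon+\epsilon_i]).$$

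For each $z\in S^j$, divide $S^1$ into closed arcs, called \emph{sectors}, so that each sector contains exactly one branch argument of $\gamma(z)$, and contains it in its interior. A sector contains at most $k+1$ branch points, counted with multiplicity. At most $k$ sectors contain more than one, and we call these \emph{bad}. A \emph{chart} at $z$ is a neighbourhood of $z$ on which no branch argument reaches an endpoint of a sector.

If two charts overlap, then a sector of one meets at most $k+3$ sectors of the other. Indeed, it contains at most $k+1$ of them, and at most one more can extend beyond each end.

\smallskip
\emph{The local construction.} Put $h=K+1$. Fix $z$ and $0\le i\le k$. Let $J^-$ be a union of sectors that includes the bad ones and contains $b$ branch points, where
\begin{equation}\label{budget}
(h+1)(b+1)\le g/2.
\end{equation}
The cover $\gamma(z)$ is simply branched outside $N_{i-1}(J^-)$. The whole surface is obtained from this outer part by attaching $b$ bands. So the outer part has at most $b+1$ components, and total genus at least $g-b$. Its components of genus greater than $h$ therefore have total genus at least $g/2$.

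Form the ribbon graph of the outer part, using vertical arcs down to $N_{i-1}(J^-)$. Since $r\le11g$, some component has genus $g'>h$ and at most $22g'$ edges. Lemma~\ref{subgraph} gives a connected subgraph $E$ of genus at least $h$ with at most $22C_hg^{3/4}$ edges.

Let $J$ be the union of $J^-$, the sectors adjacent to it, and the sectors belonging to $E$. We can take $A_E$ inside $N_i(J)$. Lemma~\ref{euclid} gives a disc
$$\Delta\subset N_i(J)\setminus N_{i-1}(J^-)$$
that contains at least $2K+2$ simple branch points, and over which the monodromy has order two. Choose $K$ disjoint handles inside $\Delta$.

For each $z$ there are only finitely many pairs $(i,J^-)$. Make the choices above for all of them, and shrink the chart at $z$ so that no branch point meets the boundary of any chosen disc.

\smallskip
\emph{Assembling the choices.} Triangulate $S^j$ so finely that the closed star of each simplex $\tau$ lies in a chart, and fix such a chart for $\tau$. We proceed by induction on $i=\dim\tau$. Let $J^-_\tau$ consist of the bad sectors of this chart, together with its sectors that meet $J_{\tau'}$ for some proper face $\tau'$. The local construction gives $J_\tau$, $\Delta_\tau$ and a set $\cB_\tau$ of $K$ handles.

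The number of sectors in $J_\tau$ is at most $\ell_i$, where $\ell_{-1}=0$ and
$$\ell_i=3\left(k+2^{k+1}(k+3)\ell_{i-1}\right)+22C_hg^{3/4}.$$
Thus $\ell_k=O_k(g^{3/4})$, and \eqref{budget} holds at every step when $g$ is large.

By construction, $\Delta_\tau$ is disjoint from $\Delta_{\tau'}$ for each proper face $\tau'$. Pass to the barycentric subdivision, whose vertices are the simplices $\tau$. Then (a) and the disjointness in (b) hold. Erasing handles does not change the monodromy group, because each $\Delta_\tau$ retains a branch point with the same transposition. \qed

\section{Complexes of tethers and of curves}\label{complexes}

\subsection{Tethers with prescribed monodromy}
Let $S$ be a connected surface with boundary, not necessarily compact, and let $\nu\in\{1,2\}$. Suppose that we are given finitely many \emph{sites}, each a $\nu$-tuple of closed discs in the interior of $S$, and finitely many \emph{colours}, each a $\nu$-tuple of points of $\partial S$. All the discs and points are disjoint.

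For each colour and each site, suppose that we are given a non-empty set of \emph{allowed} $\nu$-tuples of paths in $S$, from the points of the colour to the boundaries of the discs of the site. Near its ends, each path is a smooth arc that leaves $\partial S$, or arrives at its disc from outside. We assume that each of these sets is closed under homotopies in $S$ that are fixed near the ends. Such homotopies may pass across the discs.

A \emph{tether} is an allowed tuple of disjoint smooth embedded arcs that meet $\partial S$ and the discs only at their ends. Let $T$ be the complex whose simplices are the sets of disjoint tethers with distinct sites and distinct colours. Its vertices are actual arcs, not isotopy classes.

\begin{lemma}[Tether lemma]\label{tethers}
If $q\ge-1$, and there are at least $2q+3$ sites and at least $2q+3$ colours, then $T$ is $q$-connected.
\end{lemma}

\begin{proof}
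Every allowed tuple is homotopic to a tether. To see this, first move its paths off the discs and into general position. Then take the last crossing along one path, and push the other strand along the rest of that path and across its disc. This removes the crossing and creates no new one. In particular $T$ is non-empty, which is the case $q=-1$.

Suppose that we delete from $S$ some discs, or some tethers together with their discs. The remaining surface is connected, and its fundamental group maps onto that of $S$. It therefore satisfies the same hypotheses for the remaining sites and colours. We use this observation to argue by induction on $q$.

Fix a site $p$ and a colour $i$. Let $T_1\subset T$ be spanned by the tethers whose site is not $p$, and let $T_2\subset T_1$ be spanned by those whose colour is also not $i$. Each of the inclusions $T_2\subset T_1\subset T$ attaches cones on links of vertices, and these links are $(q-1)$-connected by induction. So $T_2\to T$ is $q$-connected. It suffices to contract in $T$ the inclusion $\phi$ of a finite subcomplex $L\subset T_2$ of dimension at most $q$.

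Choose a tether $v$ with site $p$ and colour $i$, transverse to the vertices of $L$. We will modify $\phi$, keeping the site and colour of each vertex, until its image is disjoint from $v$. Among the intersections of the tethers $\phi(x)$ with one arc of $v$, take one that is nearest to the disc. Say it lies on $a=\phi(x)$. Push this strand of $a$ along $v$ and across the disc, to obtain a tether $a'$. The strand sweeps out a disc $\Delta$. If $\Delta$ is thin enough, it misses $\phi(y)$ for every neighbour $y$ of $x$. Replacing $a$ by $a'$ thus gives a simplicial map $\phi'$ with one fewer intersection.

Let $T'$ be the tether complex for the complement of $a$, $\Delta$ and the discs of the two sites involved, omitting the colours of $a$ and $v$. It is $(q-1)$-connected by induction. Both $\phi$ and $\phi'$ send the star of $x$ into the suspension $\{a,a'\}*T'$, which is $q$-connected. They agree outside the open star, so they are homotopic.

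After finitely many steps the image lies in the link of $v$, and so it contracts.
\end{proof}

\subsection{Curves of winding number zero}
Let $\Sigma$ be a primitive type, with a fixed hyperbolic metric with geodesic boundary. A set of disjoint simple closed geodesics is \emph{admissible} if $c$ vanishes on each of them, their complement is connected, and $c$ is onto $\Z$ on the complement. Let $\cV$ be the complex whose vertices are the admissible sets of $K$ curves. Its simplices are the collections of pairwise disjoint vertices whose union is admissible.

\begin{lemma}\label{batches}
If $g$ is sufficiently large in terms of $k$, then $\cV$ is $k$-connected.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the complex whose simplices consist of a simplex of $\cV$ and a simplex of $\mathcal S_{K+1}(\Sigma)$ that can be realized disjointly. Either may be empty. Cutting along a $p$-simplex of $\cV$ leaves a connected surface of genus $g-K(p+1)$. By C5 and C1, the inclusion $\mathcal S_{K+1}(\Sigma)\to\mathcal W$ is $k$-connected for large $g$. Hence $\mathcal W$ is $k$-connected.

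On a one-holed subsurface of genus $K+1$, the class $c$ is a multiple of the intersection number with a non-separating simple closed curve. It therefore vanishes on some one-holed subsurface $R$ of genus $K$. For each vertex of $\mathcal S_{K+1}(\Sigma)$, choose such an $R$, and choose $K$ disjoint curves in $R$ with connected complement.

Adding these curves to an admissible set disjoint from $R$ preserves admissibility, since $R$ contributes nothing to the image of $c$. The choices thus define a simplicial retraction $\mathcal W\to\cV$.
\end{proof}

\section{A join-cut recursion for connectivity}\label{joincut}

The join-cut equation for Hurwitz numbers moves a simple branch point into one of the special fibres, and sums over its transposition. In the following version for spaces, the transpositions may be chosen in advance.

Fix an interval in one boundary circle of $A$, and number the sheets of $\Sigma$ over it. Let $\sigma\in\Sg_d$ be the monodromy around this circle.

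\begin{theorem}[Join-cut recursion]\label{recursion}
There is a number $G=G(k)\ge2k+6$ with the following property. Let $\Sigma$ be a primitive type with $g\ge G$, $r\le11g$ and $d\ge3$. Let $\tau_1,\dots,\tau_K$ be any transpositions. Suppose that, for every non-empty $I\subset\{1,\dots,K\}$, the space $F^\times(\Sigma')$ is $k$-connected for every primitive type $\Sigma'$ with
\begin{enumerate}
\item[(i)] $r-|I|$ branch points,
\item[(ii)] monodromy $\sigma\prod_{i\in I}\tau_i$ around the chosen circle, and
\item[(iii)] the same partition as $\Sigma$ over the other circle.
\end{enumerate}
Then $F^\times(\Sigma)$ is $k$-connected.
\end{theorem}

\subsection{Proof of the Join-cut Recursion}
Take $G$ so large that Proposition~\ref{families} and Lemma~\ref{batches} apply. Choose points $x_1,\dots,x_K$ in order in the interval. Let $y_i,y_i'\in\partial\Sigma$ be the points over $x_i$ on the two sheets exchanged by $\tau_i$.

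\smallskip
\emph{Step 1: covers with chosen arcs.} A \emph{cutting system} is a non-empty family $a=(a_i)_{i\in I}$ of disjoint arcs in $\Sigma$ such that $a_i$ joins $y_i$ to $y_i'$, each loop $f_0(a_i)$ has winding number zero, the complement of the arcs is connected, and $c$ is onto $\Z$ on this complement.

Let $E_a$ be the space of pairs $(f,b)$ of the following kind. Here $f\in F(\Sigma)$, and $b=(b_i)_{i\in I}$ is a family of disjoint smooth arcs in $A$. The arc $b_i$ leaves the boundary at $x_i$, ends at a simple branch point, and contains no other branch point. Its doubled lift is isotopic to $a_i$ relative to the ends. Finally, the part of $f$ over $A\setminus\bigcup b_i$ has monodromy $\Sg_d$. Forgetting some of the arcs gives maps among these spaces, and forgetting all of them gives a map $E_a\to F^\times(\Sigma)$.

We claim that $E_a$ is $k$-connected. The space of all families of disjoint arcs starting at the $x_i$, with free interior ends, is contractible. By isotopy extension, $E_a$ is a fibre bundle over it.

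Fix $b$. Cutting $A$ along $b$ gives an annulus. Cutting a cover along the preimage of $b$ cuts it along the $a_i$, and along slits that do not affect the topology. Since the winding numbers along the $a_i$ vanish, $f_0$ can be deformed relative to the boundary so as to fold $a_i$ onto $b_i$. It then defines a type $\Sigma'$ on the cut surface, uniquely up to homotopy. This type is primitive and satisfies (i)--(iii). Cutting and regluing identify the fibre over $b$ with $F^\times(\Sigma')$, which proves the claim.

\smallskip
\emph{Step 2: extending curves over a ball.} Let $\gamma:S^j\to F^\times(\Sigma)$, where $-1\le j\le k$. We must extend $\gamma$ over $D^{j+1}$. We may assume that it is as in Proposition~\ref{families}.

Each disc of $\cB_v$ determines a curve in $\Sigma$, namely the core of the annulus above it. The isotopy class of this curve is constant over the open star of $v$, and $c$ vanishes on it. By part (b) of the proposition, the corresponding geodesics define a simplicial map $S^j\to\cV$. By Lemma~\ref{batches}, this extends to a simplicial map on a triangulation of $D^{j+1}$ that extends the given one.

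Let $\lambda_v$ be the barycentric coordinates. At a point $z$, call the curves and discs attached to $v$ \emph{active} if $\lambda_v(z)>1/(k+3)$, and \emph{present} if $\lambda_v(z)\ge1/(k+3)$. At every point, at least $K$ curves are active, and the present curves form an admissible set. Under a small change of $z$, whatever is active remains active, and nothing new becomes present.

\smallskip
\emph{Step 3: tethers in the source.} For $z\in D^{j+1}$, cut $\Sigma$ along the present curves. Cap with discs the two circles coming from each active curve, and regard these two discs as a site. Delete the other new boundary circles. The colours are the pairs $(y_i,y_i')$.

Allow a pair of paths if they end at the two copies of one point of the active curve, and if the combined path from $y_i$ to $y_i'$ has winding number zero. This makes sense because $f_0$ extends over the discs. Allowed pairs exist because $c$ is onto. By Lemma~\ref{tethers}, the resulting complex $T(z)$ is $k$-connected.

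A vertex of $T(z)$ amounts to a curve in $\Sigma$ and an arc crossing it once. The arcs of a simplex form a cutting system. Order the vertices of each simplex by colour. By Step 2, a given simplex belongs to $T(z)$ for an open set of $z$. The pairs $(z,\text{simplex of }T(z))$ therefore form a semisimplicial space to which C4 applies, and its realization is $k$-connected.

Let $Y_\bullet$ be obtained from this space by adding to each simplex, with cutting system $a$, a point of $E_a$. By Step 1 and C3, $|Y_\bullet|$ is $k$-connected. It comes with a map
$$|Y_\bullet|\longrightarrow F^\times(\Sigma).$$
In particular $F^\times(\Sigma)$ is non-empty, which settles the case $j=-1$.

\smallskip
\emph{Step 4: tethers in the target.} For each disc $D\in\cB_v$, fix a germ of an arc arriving transversally at $\partial D$. Prolong it inside $D$ to one of the two branch points, avoiding the other. This can be done continuously over the open star of $v$, which is contractible.

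For $z\in S^j$, let $S(z)$ be obtained from $A$ by deleting the present discs that are not active, and the branch points of $\gamma(z)$ outside the present discs. The sites are the active discs, and the colours are the points $x_i$. Erasing the present handles gives an unbranched cover of $S(z)$ with monodromy $\Sg_d$.

Allow a path from $x_i$ to a site if it arrives along the chosen germ and transports $\tau_i$ to the transposition of the handle. This condition is invariant under homotopy in $S(z)$. Allowed paths exist because all transpositions are conjugate. By Lemma~\ref{tethers}, the tether complex is $k$-connected.

Being a simplex is again an open condition on $z$. We thus obtain a semisimplicial space $X_\bullet$, and by C4 the projection $|X_\bullet|\to S^j$ has a section up to homotopy.

\smallskip
\emph{Step 5: comparison.} Take a simplex of $X_\bullet$ over $z$, and prolong its tethers to arcs $b_i$ ending at branch points. Their doubled lifts are disjoint arcs from $y_i$ to $y_i'$, of winding number zero. Each crosses the core of its own handle once, and misses the cores of the other present handles. The geodesic representatives $a_i$ have the same intersection properties, so they define a simplex of $T(z)$. This simplex is locally constant in $z$.

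Deleting the tethers and the active discs from $S(z)$ does not reduce the monodromy group. Hence $(\gamma(z),b)\in E_a$. We have defined a semisimplicial map $X_\bullet\to Y_\bullet$, and the two composites
$$|X_\bullet|\to S^j\xrightarrow{\ \gamma\ }F^\times(\Sigma),\qquad |X_\bullet|\to|Y_\bullet|\to F^\times(\Sigma)$$
are equal. By Step 4, $\gamma$ factors up to homotopy through the $k$-connected space $|Y_\bullet|$. It is therefore null-homotopic. \qed

\subsection{Proof of the Lefschetz Theorem~\ref{main}}
Put $N_1=4G+k+4$. We prove by induction on $r$ that $F^\times(\Sigma)$ is $k$-connected for every primitive type satisfying one of the conditions
\begin{enumerate}
\item[(A)] $\max(m,n)\ge N_1$;
\item[(B)] $d\ge N_1+2K$ and $g+m\ge G+N_1$.
\end{enumerate}
By Theorem~\ref{manyparts}, we may assume $\max(m,n)<4g+k+4$. If (A) holds, this forces $g>G$. If (B) holds and (A) fails, then again $g>G$. In both cases $r\le10g+2k+4\le11g$, so Theorem~\ref{recursion} is available.

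Suppose that (A) holds. Choose the boundary circle opposite to a partition with at least $N_1$ parts, and choose any transpositions. Every $\Sigma'$ still satisfies (A), so the induction applies.

Suppose that (B) holds and (A) fails. Choose the circle corresponding to $\al$. Since
$$\sum_i\lfloor\al_i/2\rfloor\ge(d-m)/2\ge K,$$
there are $K$ disjoint transpositions of the form $(y\ \ \sigma(y))$. Multiplication by each of them cuts a fixed point off a cycle. So $\Sigma'$ has $m+|I|$ parts over this circle, and genus $g-|I|$. It still satisfies (B), and the induction applies again.

Finally, let $N(k)=2G+4N_1+2K$, and suppose that $r,d\ge N(k)$. If (A) fails, then $2g\ge r-2N_1\ge2G+2N_1$, so (B) holds. \qed

\section{Applications}\label{applications}

\subsection{The contribution of composite covers}
Let $t$ be the complex codimension of the closed substack $\cD\setminus\cH$ in $\cD$, with $t=\infty$ if it is empty. By Lemma~\ref{small}, $t\ge1$.

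\begin{corollary}\label{composite}
Under the hypotheses of Theorem~\ref{main}, $\pi_1(\cD)\cong\Gamma$, and $\pi_i(\cD)=0$ for $2\le i\le\min(k,2t-1)$. If $2t\le k$, then $\pi_{2t}(\cD)$ is the free abelian group on the irreducible components of codimension $t$ of $F\setminus F^\times$. In particular, it is non-zero.
\end{corollary}

\begin{proof}
The pair $(F,F^\times)$ is $(2t-1)$-connected, and $H_{2t}(F,F^\times)$ is freely generated by discs transverse to these components. Since $F^\times$ is $k$-connected, the result follows from the exact sequences of the pair and the Hurewicz theorem.
\end{proof}

For example, let $\al=\be=(d)$ with $d$ prime. There are no composite covers, so Lemma~\ref{small} gives $t\ge g$. For large $g$ and $d$, the conclusion of Theorem~\ref{main} thus holds for the entire locus where $p-q$ has order $d$.

On the other hand, let $\al=(2a,2b)$ and $\be=(2a+2b)$ with $a,b$ coprime. Let $x$ be a function of degree $2$ that is branched over $0$, $1$ and $\infty$, among other points. The functions $x^a(x-1)^b$ form a family of dimension $2g-1$ in $\cD$, which has dimension $2g$. So $t=1$, and $\pi_2(\cD)\neq0$ for all large $g$ and $d$. Theorem~\ref{main} is therefore false with $\cD$ in place of $\cH$.

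\subsection{An analogue of Mumford's conjecture}

\begin{theorem}[Stable cohomology]\label{cohomology}
For each $k$ there is a number $N'(k)$ such that, whenever $g,d\ge N'(k)$, the ring isomorphism \eqref{mumford} holds in degrees at most $k$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, it suffices to compute the cohomology of $\Gamma$. Let $\Gamma^\partial(\Sigma)$ be the group of mapping classes of $\Sigma$ that fix the boundary pointwise and preserve the homotopy class of $f_0$ relative to the boundary.

We first check that Putman's stability argument applies to these groups. Fix an interval in $\partial\Sigma$, and consider the full subcomplex of $\mathcal{TS}_1$ on the tori on which $c$ vanishes. Every one-holed subsurface of genus $2$ contains such a torus. The proof of Lemma~\ref{batches}, using $\mathcal{TS}_2$, therefore shows that this subcomplex is $\lfloor(g-5)/3\rfloor$-connected.

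The stabilizer of a simplex is the group $\Gamma^\partial$ of its complement. Given an edge, one vertex can be carried to the other by a mapping class supported in a genus $2$ neighbourhood of their union. Since $c$ vanishes there, this mapping class lies in $\Gamma^\partial$. It also commutes with the stabilizer of the edge. It follows from connectedness that the action is transitive on vertices when $g\ge5$. By passing to complements, it is transitive on $p$-simplices when $g-p\ge5$.

These are the hypotheses of Quillen's stability argument (see \cite[Sect.~3]{pu}). Hence adding a torus on which $c$ vanishes induces an isomorphism on $H_i(\Gamma^\partial)$ once $g$ is large in terms of $i$ alone.

The space $B\Gamma^\partial$ is a component of the moduli space of oriented surfaces with a map to $S^1$ that is fixed on the boundary and onto on $\pi_1$. By \cite[Thm.~1.5]{gr2}, applied to the tangential structure $BSO(2)\times S^1$, its homology after adding infinitely many such tori is that of a component of $\Omega^\infty(MTSO(2)\wedge S^1_+)$. Let $e$ be the vertical Euler class, let $\theta$ be the class pulled back from $S^1$, and let $\pi_!$ be integration along the fibres. In the stable range we obtain
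$$H^*(\Gamma^\partial;\Q)=\Q[\kappa_1,\kappa_2,\dots]\otimes\Lambda[\nu_1,\nu_3,\dots],$$
where $\kappa_i=\pi_!(e^{i+1})$ and $\nu_{2i-1}=\pi_!(e^i\theta)$.

Now let $W$ be the moduli space of surfaces with a map to $S^1$ in the class $c$, with the boundary circles labelled but not parametrized. There is a fibration $S^1\to W\to B\Gamma$, whose fibre rotates the target. The moduli space of oriented circles with a map of degree $a\ne0$ to $S^1$ is $B(\Z/a)$. Hence $B\Gamma^\partial\to W$ is, up to homotopy, a finite covering, and it is injective on rational cohomology.

The classes $\kappa_i$ and $\nu_{2i-1}$ are already defined on $W$, since the boundary direction trivializes the vertical tangent bundle along the boundary. So $W$ and $B\Gamma^\partial$ have the same rational cohomology in the stable range.

Finally, $\nu_1$ takes the value $\pm\chi(\Sigma)\ne0$ on the fibre $S^1$. By the Leray-Hirsch theorem, $H^*(B\Gamma;\Q)\cong H^*(W;\Q)/(\nu_1)$, and the result follows.
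\end{proof}

\end{document}
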